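\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\OV}{\mathrm{OV}}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\Apx}{\mathrm{Apx}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Inner Product and Closest Pair \\ Are Almost as Easy as Orthogonal Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

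\maketitle

\begin{abstract}
How small can $\delta$ be if a $(1+\delta)$-approximation to the (bichromatic) closest pair among $N$ points is to be computed in time $N^{2-\epsilon}$? The algorithm of Alman, Chan, and Williams (FOCS 2016) achieves $\delta\approx\epsilon^3$. Abboud and Ron-Zewi (2023) showed that $\delta\approx\epsilon^4$ is impossible if the known algorithms for the exact inner product (IP) problem are optimal, and they asked for the true dependence.

We show that $\delta$ can be \emph{exponentially} small. Our main result is a deterministic algorithm that solves IP in dimension $c\log N$, and also counts the solutions, in time $N^{2-1/\polylog(c)}$. Earlier algorithms saved only $1/\poly(c)$ in the exponent. It follows that Euclidean closest pair can be $(1+\delta)$-approximated in time $N^{2-1/\polylog(1/\delta)}$. This is optimal up to the power of the logarithm, unless the $N^{2-1/O(\log c)}$ algorithm for Orthogonal Vectors can be improved. Our bound holds up to dimension $2^{(\log N)^{\Omega(1)}}$, and it extends to exact Hamming closest pair, maximum inner product, and Max-SAT.

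The algorithm tests the inner product modulo $O(\log c)$ small primes. The main work is to combine tests in different characteristics at a cost that is only polynomial in their number.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fine-grained complexity explains the running times of problems in P by reducing a few core problems to them. For similarity search in high dimension, the core problem is \emph{Orthogonal Vectors} (OV): given sets $A,B\subseteq\bits^d$ of size $N$, decide whether $\ip ab=0$ for some $a\in A$ and $b\in B$. In dimension $d=c\log N$, the best known algorithms take time $N^{2-1/O(\log c)}$ \cite{AWY15,CW21}. The \emph{Orthogonal Vectors Conjecture} (OVC) says that the saving in the exponent must tend to zero as $c$ grows. It was originally derived from the Strong Exponential Time Hypothesis \cite{Wil05}. Refutations of that hypothesis have recently been announced \cite{Cla26,Ope26}, but OVC remains open, and the bound above is still the best known (see \cite{Chu26}).

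In the \emph{inner product} (IP) problem, the target $0$ is replaced by a given integer $\sigma$. The \emph{IP assumption} says that for every $\epsilon>0$ there is a constant $c_{\mathrm{ip}}(\epsilon)$ such that IP in dimension $c_{\mathrm{ip}}(\epsilon)\log N$ has no $N^{2-\epsilon}$-time algorithm. Chen and Williams \cite{CW19} proved that this assumption is equivalent to OVC. Quantitatively, however, IP has appeared to be exponentially harder than OV. The algorithm of Alman and Williams \cite{AW15} saves only $\epsilon\approx 1/c$ in the exponent.\footnote{The symbol $\approx$ suppresses polylogarithmic factors.} For maximum inner product and Hamming closest pair, both of which reduce to IP, the best saving is $\epsilon\approx 1/\sqrt c$ \cite{ACW16}. A saving comparable to that for OV was known only on random inputs \cite{AAZ25}.

\subsection{Approximate closest pair}

The same gap appears in the \emph{closest pair} (CP) problem, where the goal is to compute $\min_{a\in A,b\in B}\dist(a,b)$. A $(1+\delta)$-approximation in the Euclidean metric can be found in time $N^{2-\epsilon}$ with $\epsilon\approx\delta$ by locality-sensitive hashing \cite{IM98}, with $\epsilon\approx\delta^{1/2}$ by Valiant's algorithm \cite{Val15}, and with $\epsilon\approx\delta^{1/3}$ by the polynomial method \cite{ACW16,ACW20}.

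On the hardness side, Rubinstein \cite{Rub18}, building on \cite{ARW17}, proved under OVC that $\epsilon$ must tend to zero with $\delta$. Chen and Williams \cite{CW19} gave a reduction from IP with only a polynomial loss, and Abboud and Ron-Zewi \cite{AR23} sharpened it to rule out $\delta\approx(\epsilon/c_{\mathrm{ip}})^2$. If $c_{\mathrm{ip}}\approx1/\epsilon$, their result places the best possible $\delta$ between $\epsilon^4$ and $\epsilon^3$. If one assumes only that the algorithms for OV are optimal, the same reduction rules out just $\delta=\exp(-\Theta(1/\epsilon))$. They left open the problem of determining the dependence of $\delta$ on $\epsilon$.

\subsection{Our results}

We show that there is no exponential gap between IP and the known bound for OV.

\begin{thm}\label{thm:main}
Let $2\le c\le 2^{(\log N)^{1/21}}$ and $d\le c\log N$. There is a deterministic algorithm that, given $A,B\subseteq\bits^d$ of size $N$, runs in time
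$$N^{2-\Omega(1/\log^{13}c)}$$
and computes, for every $a\in A$ and every $\sigma\in\{0,\ldots,d\}$, the number of $b\in B$ with $\ip ab=\sigma$.
\end{thm}

So if the IP assumption holds, then $c_{\mathrm{ip}}(\epsilon)\ge\exp(\Omega(\epsilon^{-1/13}))$. In every polylogarithmic dimension, the running time is $N^{2-1/\poly(\log\log N)}$. By a standard dimension reduction we obtain the following.

\begin{thm}\label{thm:apx}
Let $2^{-(\log N)^{1/22}}\le\delta\le 1/2$ and $d\le N$. Closest pair in dimension $d$, in the Hamming, $\ell_1$, or Euclidean metric, can be $(1+\delta)$-approximated with high probability in time
$$N^{2-\Omega(1/\log^{13}(1/\delta))}+dN^{1+o(1)}.$$
\end{thm}

Thus time $N^{2-\epsilon}$ suffices for $\delta=\exp(-\Omega(\epsilon^{-1/13}))$, and no polynomial in $\epsilon$ is the right answer to the question of \cite{AR23}. Combined with their reduction, Theorem \ref{thm:apx} shows that the best possible dependence is
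$$\delta=\exp\big(-(1/\epsilon)^{\Theta(1)}\big),$$
unless the saving $1/O(\log c)$ for OV can be improved (Corollary \ref{cor:tight}). Section \ref{sec:apps} gives further consequences for exact closest pair and Max-SAT.

Our results do not refute OVC or improve the algorithms for OV. The exponent $13$ has not been optimized, the hidden constants are very large, and we do not know whether the exponent can be lowered to $1$.

\subsection{Proof overview}

We first recall the polynomial method and the use of small primes, and explain why combining them directly gains nothing. We then describe the two steps that remove the obstacle.

\paragraph{The polynomial method \cite{AWY15,CW21}:}
Let $M$ be the $N\times N$ Boolean matrix that marks the pairs to be counted, and divide each row into \emph{groups} of $2^g$ entries. Suppose that $M$ is congruent to a low-rank integer matrix modulo a number larger than $2^g$. Then rectangular matrix multiplication computes all group sums in time about $N^2/2^g$. For OV, the modulus-amplifying polynomials of \cite{BT94} give rank $c^{O(g)}$, which allows $g=\Theta(\log N/\log c)$. For IP, the known polynomials have degree at least $g\cdot c^{\Omega(1)}$, and this is the source of the polynomial loss.

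\paragraph{Small primes \cite{Che20,AR23}:}
The Merlin--Arthur protocols of Chen and of Abboud and Ron-Zewi suggest a way to lower the degree. Split the coordinates into blocks of length $\poly(c)$, guess the inner product in each block, and check the guesses modulo each prime up to $O(\log c)$. For a fixed guess, $M$ becomes an entrywise product of $r=O(\log c)$ Boolean matrices $M_1,\ldots,M_r$. Each $M_t$ is congruent, modulo a power of its own prime, to an integer matrix $Z_t$ of rank $2^{g\cdot\polylog(c)}$.

The moduli are different, and this is the obstacle. We may replace $M_1$ by $Z_1$, but the entries of $Z_1$ have many more than $g$ bits. To replace $M_2$ next we need a correspondingly larger modulus, hence a larger rank and still larger entries. These losses multiply over the $r$ primes, and the total loss is again polynomial in $c$.

\paragraph{This work, first step -- from low rank to blind functions:}
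Write the row and column indices as tuples of variables, and call a function \emph{blind} to a variable if it does not depend on it. We show that a low-rank matrix is a sum of very few terms, far fewer than its rank, each of which is a product of two blind functions after a change of variables. Unlike low rank, blindness is inherited by each bit of a function. So we can split the terms into bits, after which all group sums are again at most $2^g$. The next prime can then be handled with no increase in precision.

Behind this step is an idea of Alman and Vassilevska Williams \cite{AV26}, who built on the algorithms of Sch\"onhage \cite{Sch81} and Coppersmith \cite{Cop82}: an entry of a thin matrix product can be recovered from a table smaller than the product, together with a few multiplications. We need the factor by which the table is smaller to be a large power of the number of table entries that are read. We achieve this with an identity based on an error-correcting code.

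\paragraph{This work, second step -- summing products of blind functions:}
It remains to compute the group sums of a product of $k=O(r)$ functions, each blind to a different variable. This is a form of the hyperclique problem. Fischer \cite{Fis26} recently gave a polynomial speedup for that problem for every fixed $k$, by induction on $k$ (see also \cite{CIMY26}). As in \cite{Cla26}, the idea is to write the sum as terms in which variables have been exchanged, plus correction terms that are cheap to evaluate in another order.

Since $k$ is about $\log c$, we need a saving that decays only polynomially in $k$. We treat the product as a sequence of $k$ diagonal operators. Between consecutive operators, we write the identity as a low-rank operator plus one that aligns almost all of the ignored coordinates of the two neighbors. This splitting comes from interpolating parity on the middle layers of the cube, as in the non-rigidity theorem of Alman and Williams \cite{AW17}. Between two low-rank operators, all factors then ignore common coordinates, so a single small matrix can be applied to a large batch of vectors at once.

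We prove everything that we need for both steps, and use no theorem of \cite{AV26,Fis26,CIMY26,Cla26,Ope26}.

\paragraph{Paper organization.}
Section \ref{sec:prelim} contains definitions and fixes the parameters. Section \ref{sec:primes} reduces IP to a product of modular matrices. Sections \ref{sec:blind} and \ref{sec:sum} carry out the two steps above, and Section \ref{sec:alg} combines them to prove Theorem \ref{thm:main}. Theorem \ref{thm:apx} and the other applications are in Section \ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $[n]=\{1,\ldots,n\}$ and $\Z_q=\Z/q\Z$, and $M\star M'$ denotes the entrywise product of two matrices. We work on a word RAM with $O(\log N)$-bit words. The input sets may contain repeated vectors.

\subsection{Problems in fine-grained complexity}

\begin{defn}[Inner Product]
An instance of $\IP_{N,d}$ consists of $A,B\subseteq\bits^d$ of size $N$ and an integer $\sigma$. It asks whether $\ip ab=\sigma$ for some $(a,b)\in A\times B$. The case $\sigma=0$ is $\OV_{N,d}$.
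\end{defn}

\begin{defn}[Approximate Closest Pair]
An instance of $\delta$-$\Apx$-$\CP_{N,d,\dist}$ consists of $A,B\subseteq\Z^d$ of size $N$, with coordinates of $O(\log N)$ bits (Boolean coordinates for the Hamming metric). It asks for a number between $\rho$ and $(1+\delta)\rho$, where $\rho=\min_{a\in A,b\in B}\dist(a,b)$.
\end{defn}

\subsection{Algebraic tools}

\paragraph{Modulus amplification \cite{BT94}.}
For $e\ge1$, let $E_e(u)=(1-u)^e\sum_{i<e}\binom{e+i-1}{i}u^i$. This integer polynomial has degree $2e-1$ and is divisible by $(1-u)^e$. It is congruent to $1$ modulo $u^e$, because the sum is a truncation of the power series of $(1-u)^{-e}$. Hence
\begin{equation}\label{eq:amp}
u\equiv0 \ (\mathrm{mod}\ p)\ \Rightarrow\ E_e(u)\equiv1\ (\mathrm{mod}\ p^e),\qquad
u\equiv1 \ (\mathrm{mod}\ p)\ \Rightarrow\ E_e(u)\equiv0\ (\mathrm{mod}\ p^e).
\end{equation}

\paragraph{Roots of unity.}
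Let $q\ge2$ be a power of two, let $\zeta\ge2$ be a power of two, and let $P=\zeta^{q/2}+1$. In $\Z_P$ the number $q$ is invertible and $\zeta^{q/2}=-1$. It follows that $\sum_{h\in\Z_q}\zeta^{h\xi}=0$ for every nonzero $\xi\in\Z_q$. So Fourier inversion and Parseval's identity hold for $\Z_P$-valued functions on powers of $\Z_q$.

\subsection{Parameters}

In Sections \ref{sec:primes}, \ref{sec:blind}, and \ref{sec:alg}, the integers $L$ and $g$ satisfy
$$L_0\le L\le(\log N)^{1/20},\qquad g=\left\lfloor\frac{\log N}{L^{13}}\right\rfloor,$$
where $L_0$ is a sufficiently large absolute constant. All inequalities in those sections are claimed for such an $L_0$. We have $g\ge L^7/2$ and $g/L\ge(\log N)^{3/10}/2$. In particular, each $\polylog(N)$ factor that occurs is at most $2^{g/(16L)}$. We also set
$$R=2^{24L^2g}\le N^{1/100}.$$

\section{From IP to a product of modular matrices}\label{sec:primes}

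\begin{defn}[Modular matrix]
A \textsf{modular matrix} is a matrix $M\in\bits^{N\times N}$ that is given by a modulus $2^g<P'\le N$ and matrices $X,Y\in\{0,\ldots,P'-1\}^{N\times R}$ with $M\equiv XY^{\top}\pmod{P'}$.
\end{defn}

\begin{lem}[From $\IP$ to modular matrices]\label{lem:primes}
Let $d\le2^L\log N$. The counting problem of Theorem \ref{thm:main} reduces to at most $2^{g/8}$ instances of the following problem: given $r\le L$ modular matrices, compute the row sums of $M_1\star\cdots\star M_r$. The reduction is deterministic and takes time $N^{1.1}$ per instance.
\end{lem}

\begin{proof}
Pad the vectors with zeros so that $d=2^{L+1}L^{13}g$. Split the coordinates into $m=\lceil d/T\rceil$ blocks of length at most $T=2^{2L}$. Then $m(2L+1)\le g/8$. Let $y_t(a,b)$ be the inner product of $a$ and $b$ in block $t$.

There are at most $2^{g/8}$ vectors $\mu\in\{0,\ldots,T\}^m$. For each of them, and each $a$, we count the $b$'s with $y_t(a,b)=\mu_t$ for all $t$, and add the result to the count for $\sigma=\sum_t\mu_t$.

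Fix $\mu$. For a prime $p\le4L$, let $M^{(p)}(a,b)\in\bits$ indicate that $y_t(a,b)\equiv\mu_t\pmod p$ for all $t$. By the prime number theorem, there are at most $L$ such primes, and their product exceeds $T$. So the entrywise product of the matrices $M^{(p)}$ marks exactly the pairs to be counted. It remains to show that each $M^{(p)}$ is modular. We take $P'=p^{g+1}$.

Put $u_t=(y_t-\mu_t)^{p-1}$, which is $0$ or $1$ modulo $p$. By \eqref{eq:amp}, $M^{(p)}\equiv\prod_tE_{g+1}(u_t)\pmod{P'}$. Set $E_0=0$ and $E'_i=E_{i+1}-E_i$. Then $E_{g+1}=\sum_{i=0}^gE'_i$, the degree of $E'_i$ is at most $2i+1$, and $p^i$ divides $E'_i(u_t)$. Therefore
$$M^{(p)}\equiv\sum_{i_1+\cdots+i_m\le g}\ \prod_{t=1}^mE'_{i_t}(u_t)\pmod{P'}.$$
The right side is an integer polynomial in the bits $a_1b_1,\ldots,a_db_d$, of degree at most $(p-1)(2g+m)\le12Lg$. After making it multilinear, it has at most $(ed/(12Lg))^{12Lg}\le R$ monomials. Each monomial is a function of $a$ times a function of $b$, which gives $X$ and $Y$.

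Modulo $P'$, the coefficient of each monomial can be found by M\"obius inversion from at most $2^{12Lg}$ values of the Boolean function that defines $M^{(p)}$. So $X$ and $Y$ can be written down in time $NR^2\poly(d)\le N^{1.1}/L$.
\end{proof}

\section{From low rank to blind functions}\label{sec:blind}

We identify the row indices of a matrix with the assignments to some \emph{row variables}, each ranging over a finite set, and likewise for columns. A \emph{position} is an assignment to all the variables. A function is \emph{blind} to a variable if its value does not depend on that variable.

We use the following parameters. Let $j=\lfloor g/(L\log^2L)\rfloor$. Let $s$ be the least power of two with $sj\ge gL^8\log^5L$, and put
$$\lambda=sj,\qquad q=2s,\qquad H=\left\lceil\frac{\log R}{2j}\right\rceil,\qquad w=2^{64},\qquad \Gamma=\Z_q^{[j]\times[s]\times[w]}.$$
Then
\begin{equation}\label{eq:params}
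q\le L^{10},\qquad q^{2j}\le2^{g/(16L)},\qquad H=O(L^3\log^2L),\qquad\log|\Gamma|=O(\lambda\log L).
\end{equation}
Let $\zeta$ be the least power of two for which $P=\zeta^{q/2}+1$ exceeds $N^3$. Then $\log P=O(\log N)$.

\begin{defn}[Workspace]
A \textsf{workspace} consists of a row variable $x\in\bits^\lambda$, a column variable $x'\in\bits^\lambda$, and $H$ \textsf{slots}. Each slot consists of row variables $\ell\in\bits^\lambda$ and $\alpha\in\Gamma$, and a column variable $\beta\in\Gamma$.
\end{defn}

By \eqref{eq:params}, an assignment to a workspace has $O(gL^{11}\log^8L)\le(\log N)/(200L)$ bits.

\begin{defn}[Blind product]
A \textsf{blind product} on a workspace is a product $f\cdot f'$ of two functions on positions, together with a permutation $\theta$ of the positions, such that:
\begin{itemize}
\item $\theta$ reads and changes only variables of the workspace.
\item There are two distinct $\lambda$-bit variables of the workspace such that $f\circ\theta$ is blind to the first and $f'\circ\theta$ is blind to the second.
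\end{itemize}
\end{defn}

\begin{lem}[Decomposition Lemma]\label{lem:decomp}
Let $X,Y$ be matrices over $\Z_P$ with $R$ columns and at most $2N$ rows, and suppose that the variables indexing $Z=XY^\top$ include a workspace. Then $Z$ is a sum of at most $(H+1)q^{2j}$ blind products on this workspace, with values in $\Z_P$. After deterministic preprocessing in time $N^22^{-g}$, each of the functions and permutations involved can be evaluated in time $\polylog(N)$.
\end{lem}

The rest of this section proves the lemma. Each slot will reduce the inner dimension by a factor of about $4^j$, at the price of $q^{2j}$ blind terms.

\paragraph{The code:}
We need words $C(\ell)\in[w]^{[j]\times[s]}$, for $\ell\in\bits^\lambda$, such that any two agree in at most $\lambda/32$ places. Choose them greedily. Each word excludes at most $2^\lambda w^{\lambda-\lambda/32}=w^\lambda/2^\lambda$ words, so the process succeeds. It takes time $2^{O(\lambda)}\le N$.

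Define two disjoint subsets of $\Z_q^j$ by
$$S_1=\{s/2+1,\ldots,s\}^j,\qquad S_0=\Big\{\xi\in\{0,\ldots,s\}^j:\ \sum_i\xi_i\le\lambda/32\Big\}.$$
We have $|S_1|=(s/2)^j$ and $|S_0|\le\binom{sj/32+j}{j}\le(e(s/32+1))^j\le(s/4)^j$.

For $h\in\Z_q^j$, let $u_\ell(h)\in\Gamma$ have the entry $h_i$ in coordinate $(i,n,C(\ell)_{i,n})$, for all $i\in[j]$ and $n\in[s]$. For $\xi\in S_1$, let $v_{\ell,\xi}\in\Gamma$ have the entry $1$ in coordinate $(i,n,C(\ell)_{i,n})$, for all $i\in[j]$ and $n\le\xi_i$. All other entries of both vectors are zero. Then $\ip{v_{\ell',\xi}}{u_\ell(h)}=\ip\eta h$, where $\eta_i$ is the number of $n\le\xi_i$ with $C(\ell)_{i,n}=C(\ell')_{i,n}$. In particular,
\begin{equation}\label{eq:code}
\ip{v_{\ell',\xi}}{u_\ell(h)}=\ip\eta h\ \text{ for all }h,\qquad\text{where }
\begin{cases}\eta=\xi&\text{if }\ell'=\ell,\\ \eta\in S_0&\text{if }\ell'\ne\ell.\end{cases}
\end{equation}

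\paragraph{One slot:}

\begin{claim}\label{clm:slot}
Let vectors $X(\ell,\alpha),Y(\beta)\in\Z_P^{n}$ be given for all $\ell\in\bits^\lambda$ and $\alpha,\beta\in\Gamma$. Then
\begin{equation}\label{eq:slot}
\ip{X(\ell,\alpha)}{Y(\beta)}=\sum_{h,h'\in\Z_q^j}G_{h,h'}\big(\alpha+u_\ell(h),\,\beta+u_\ell(h')\big)+\ip{X'(\ell,\alpha,\beta)}{Y'(\ell,\alpha,\beta)}
\end{equation}
for some functions $G_{h,h'}:\Gamma^2\to\Z_P$ and vectors $X',Y'$ of dimension at most $n/4^j+|S_0|^2$. The array $X'$ is computed from the array $X$ alone, and $Y'$ from $Y$ alone.
\end{claim}

\begin{proof}
Pad the vectors with zeros and cut them into pieces $X_{\xi,\xi'}$ and $Y_{\xi,\xi'}$ of length $\lceil n/|S_1|^2\rceil$, indexed by $\xi,\xi'\in S_1$. Define
\begin{align*}
\phi_h(\alpha,\beta)&=\sum_{\ell'}\sum_{\xi,\xi'\in S_1}\zeta^{\ip{v_{\ell',\xi}}\alpha+\ip{v_{\ell',\xi'}}\beta}\,X_{\xi,\xi'}\big(\ell',\alpha-u_{\ell'}(h)\big),\\
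\psi_{h'}(\alpha,\beta)&=\sum_{\ell'}\sum_{\xi,\xi'\in S_1}\zeta^{-\ip{v_{\ell',\xi}}\alpha-\ip{v_{\ell',\xi'}}\beta}\,Y_{\xi,\xi'}\big(\beta-u_{\ell'}(h')\big),\\
G_{h,h'}(\alpha,\beta)&=q^{-2j}\,\ip{\phi_h(\alpha,\beta)}{\psi_{h'}(\alpha,\beta)}.
\end{align*}
Fix $(\ell,\alpha,\beta)$, and take Fourier expansions in $(h,h')$:
\begin{align*}
\phi_h\big(\alpha+u_\ell(h),\beta+u_\ell(h')\big)&=\sum_{\eta,\eta'\in\Z_q^j}\Phi(\eta,\eta')\,\zeta^{\ip\eta h+\ip{\eta'}{h'}},\\
\psi_{h'}\big(\alpha+u_\ell(h),\beta+u_\ell(h')\big)&=\sum_{\eta,\eta'\in\Z_q^j}\Psi(\eta,\eta')\,\zeta^{-\ip\eta h-\ip{\eta'}{h'}}.
\end{align*}
By Parseval's identity, the sum over $h,h'$ in \eqref{eq:slot} equals $\sum_{\eta,\eta'}\ip{\Phi(\eta,\eta')}{\Psi(\eta,\eta')}$. We use \eqref{eq:code} to see where each term of $\phi$ and $\psi$ contributes.
\begin{itemize}
\item A term with $\ell'=\ell$ contributes only at $(\xi,\xi')\in S_1\times S_1$. It contributes $\omega X_{\xi,\xi'}(\ell,\alpha)$ to $\Phi$ and $\omega^{-1}Y_{\xi,\xi'}(\beta)$ to $\Psi$, where $\omega=\zeta^{\ip{v_{\ell,\xi}}\alpha+\ip{v_{\ell,\xi'}}\beta}$.
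\item A term of $\phi$ with $\ell'\ne\ell$ depends on $h'$ only through a factor $\zeta^{\ip{\eta'}{h'}}$ with $\eta'\in S_0$. So it contributes only on $\Z_q^j\times S_0$.
\item A term of $\psi$ with $\ell'\ne\ell$ depends on $h$ only through a factor $\zeta^{-\ip{\eta}{h}}$ with $\eta\in S_0$. So it contributes only on $S_0\times\Z_q^j$.
\end{itemize}
Since $S_0\cap S_1=\emptyset$, the supports of $\Phi$ and $\Psi$ meet only in $S_1\times S_1$ and $S_0\times S_0$. The sum over $S_1\times S_1$ is exactly $\ip{X(\ell,\alpha)}{Y(\beta)}$. So \eqref{eq:slot} holds if $X'(\ell,\alpha,\beta)$ is the concatenation of the vectors $-\Phi(\eta,\eta')$ over $S_0\times S_0$, and $Y'(\ell,\alpha,\beta)$ is that of the vectors $\Psi(\eta,\eta')$. Their dimension is $|S_0|^2\lceil n/|S_1|^2\rceil\le n/4^j+|S_0|^2$.
\end{proof}

\paragraph{All slots:}
We maintain the following invariant. After $\nu$ slots, $Z$ is the sum of $\nu q^{2j}$ blind products and a remainder $\ip{X^{(\nu)}}{Y^{(\nu)}}$ of dimension at most $R/4^{j\nu}+2|S_0|^2$. The vector $X^{(\nu)}$ depends only on the first $\nu$ slots and on row variables, and $Y^{(\nu)}$ depends only on the first $\nu$ slots and on column variables. This holds for $\nu=0$.

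To process the next slot $(\ell,\alpha,\beta)$, apply Claim \ref{clm:slot} to the remainder, for every assignment to the variables outside this slot. The new remainder has the required form, by the last sentence of the claim. For fixed $h,h'$, let $f$ be the corresponding term of \eqref{eq:slot}, viewed as a function on all positions. Let $f'=1$, and let
$$\theta(\ell,\alpha,\beta)=\big(\ell,\ \alpha-u_\ell(h),\ \beta-u_\ell(h')\big).$$
Then $f\circ\theta$ is blind to $\ell$ and $f'\circ\theta$ is blind to $x$. So this term is a blind product.

After $H$ slots, the remainder has dimension at most $1+2|S_0|^2\le q^{2j}$. Each of its coordinates gives a blind product with $\theta$ the identity, since $X^{(H)}$ is blind to $x'$ and $Y^{(H)}$ is blind to $x$.

\paragraph{Running time:}
The quantities $R$ and $q^{2j}$, and the number of assignments to the workspace, are all at most $N^{1/100}$. Outside the workspace, each of the arrays $\phi,\psi,X^{(\nu)},Y^{(\nu)}$ depends only on row variables or only on column variables. So these arrays can be computed directly from their definitions in time $N^{1.5}$.

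For each slot and each $h,h'$, the table of $G_{h,h'}$ is indexed by all variables except $\ell$. It therefore has at most $4N^2/2^\lambda$ entries, each an inner product of length at most $R+q^{2j}$. Since $\lambda\ge L^8g$, computing all these tables directly takes time at most $N^22^{-2g}$. After that, every function is evaluated by a table lookup. This proves Lemma \ref{lem:decomp}.

\section{Summing products of blind functions}\label{sec:sum}

This section is independent of the previous ones, and its notation is local. Its goal is the following lemma, in which direct summation would cost $2^g$ per sum.

\begin{lem}[Summation Lemma]\label{lem:sum}
There is a constant $C$ such that the following holds. Let $k\ge C$ be a power of two, let $g\ge k^3$, and let $\lambda\ge Cgk^8\log^4k$. Let $f_1,\ldots,f_k$ be Boolean functions of variables $x_0,\ldots,x_k\in\bits^\lambda$ and $z\in\bits^g$, where $f_i$ is blind to $x_i$. Then the sums
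$$\sum_{z\in\bits^g}\ \prod_{i=1}^kf_i(x_0,\ldots,x_k,z),$$
for all $x_0,\ldots,x_k$, can be computed deterministically with $2^{g/8}\poly(\lambda)$ steps and function evaluations per sum, amortized.
\end{lem}

\subsection{Applying one matrix to many vectors}

A $D\times D$ matrix can be applied to a large enough polynomial number of vectors at cost $D^{1+\eta}$ per vector, for any fixed $\eta>0$ \cite{LR83,Cop97}. We need the number of vectors to be only $D^{\poly(1/\eta)}$, and we need a bound that is uniform in $\eta$. We give a direct proof, and do not try to compete with the recent bounds on rectangular matrix multiplication cited in \cite{Fis26}. The proof uses ranked subset convolution \cite{BHKK07} and polynomial designs \cite{NW94}.

\begin{lem}\label{lem:batch}
Let $Q\ge16$ be a power of two, let $D\ge Q^{Q^2}$, and let $W\ge D^{4Q^2}$. Over any commutative ring, a $D\times D$ matrix $F$ can be applied to $W$ vectors deterministically, with $WD^{1+5/Q}\polylog(D)$ steps and ring operations.
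\end{lem}

\begin{proof}
Let $j$ be the least integer with $(Q-1)^{Qj}\ge D$, so that $j\ge Q$. Put $u=Qj$ and $m=Q^3j$. We work with strings in $\{0,\ldots,Q-1\}^m$, and $|y|$ denotes the size of the support of $y$.

\emph{A set system.} We first construct a family $\mathcal U$ of $Q^{(Q-2)j}$ subsets of $[m]$, each of size $u$, with the following property. Let $\Omega_U$ be the set of strings that vanish on $U$ and on no other member of $\mathcal U$. Then $|\Omega_U|\ge2^{-j}Q^{m-u}$ for every $U\in\mathcal U$.

By taking the $j$-fold product on disjoint ground sets, it suffices to treat $j=1$. Fix $Q$ points of $\F_{Q^2}$, and let $\mathcal U$ consist of the graphs, over these points, of the $Q^{Q-2}$ polynomials of degree less than $Q/2-1$. A random string that vanishes on $U$ also vanishes on $U'$ with probability $Q^{|U\cap U'|-Q}$. Each $J\subseteq U$ lies in at most $Q^{Q-2-2|J|}$ members other than $U$. So the probability of vanishing on some $U'\ne U$ is at most
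$$\sum_{J\subseteq U}Q^{Q-2-2|J|}\,Q^{|J|-Q}=Q^{-2}(1+1/Q)^Q\le1/2,$$
as required. All the sets $\Omega_U$ can be listed by exhaustive search in $O(Q^{2m})$ steps.

\emph{An operator.} If strings $y$ and $z$ agree wherever both are nonzero, let $y\vee z$ be their union. Let $C_z$ be the $Q^m\times Q^m$ matrix that maps the basis vector $y$ to $y\vee z$ if the union is defined, and to zero otherwise. For each $U\in\mathcal U$, fix distinct strings $z(U,1),\ldots,z(U,D)$ whose support is exactly $U$. Define
$$\mathcal F=\sum_{U\in\mathcal U}\ \sum_{i,i'\in[D]}F[i,i']\cdot C_{z(U,i)}\otimes C_{z(U,i')}^\top.$$

We claim that $\mathcal F$ can be applied to a vector with $O(mQ^{2m})$ ring operations. Let $V[p,y]=1$ if $p$ agrees with $y$ on the support of $y$, and $V[p,y]=0$ otherwise. Then $VC_z=\Lambda_zV$, where $\Lambda_z$ is diagonal with entries $V[p,z]$. The matrix $V$ is the $m$-th Kronecker power of the identity matrix with its first column replaced by ones. So $V$ has an integer inverse, and each of $V^{\pm1}$ and their transposes can be applied, one coordinate at a time, with $O(mQ^m)$ additions and subtractions. Now
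$$\mathcal F=(V^{-1}\otimes V^\top)\,\Lambda\,(V\otimes V^{-\top}),$$
where $\Lambda$ is diagonal. Its diagonal is obtained by applying $V\otimes V$ to the vector that has $F[i,i']$ at each address $(z(U,i),z(U,i'))$. This proves the claim.

The term $(U,i,i')$ of $\mathcal F$ sends address $(y_1,y_2)$ to address $(p_1,p_2)$ exactly when $p_1=y_1\vee z(U,i)$ and $y_2=p_2\vee z(U,i')$. Define the \emph{level} of $(y_1,y_2)$ as $|y_1|-|y_2|$. Such a transition raises the level by at most $2u$, with equality exactly when both $y_1$ and $p_2$ vanish on $U$. Let $\mathcal F^*$ keep only the transitions with equality. We can apply $\mathcal F^*$ by applying $\mathcal F$ to each of the $2m+1$ levels separately.

\emph{The batch.} We process one input vector for each triple $(U,y,y')$ with $y,y'\in\Omega_U$. Store its entry $i'$ at the address $(y,\,y'\vee z(U,i'))$. These addresses are all distinct, since $y$ determines $U$. Apply $\mathcal F^*$ and read the address $(y\vee z(U,i),\,y')$. Since $y'$ vanishes on no other member of $\mathcal U$, only the terms $(U,i,\cdot)$ contribute there, and they read exactly the addresses $(y,\,y'\vee z(U,i'))$. So we obtain entry $i$ of $F$ times the input vector.

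The number of triples is at most $Q^{2m}$, and at least $Q^{2m}/\big(Q^u(4Q^2)^j\big)$. Using $(1-1/Q)^Q\ge1/4$ and the minimality of $j$, we get
$$Q^u(4Q^2)^j\le D\cdot Q^Q\cdot(16Q^2)^j\le D^{1+5/Q}.$$
Here $Q^Q\le D^{1/Q}$ by assumption, and $(16Q^2)^j\le Q^{3j}\le(Q-1)^{4(j-1)}\le D^{4/Q}$ because $j\ge Q\ge16$. So a full batch costs $D^{1+5/Q}\poly(m)$ per vector, where $m=\polylog(D)$. Finally, $Q^{2m}=(Q^u)^{2Q^2}\le D^{4Q^2}\le W$, so padding the last batch at most doubles the cost.
\end{proof}

\subsection{Proof of the Summation Lemma}

Set
$$\kappa=\log k,\qquad\Delta=2kg,\qquad m=4k\Delta=8k^2g,\qquad G=(\F_2^\kappa)^m,\qquad D=|G|=2^{\kappa m}.$$
The sums lie in $\{0,\ldots,2^g\}$, so we compute them modulo $2^g+1$. In this ring we may divide by $2$.

\paragraph{A change of variables:}
From each of $x_1,\ldots,x_k$, take $m$ blocks $x_{i,1},\ldots,x_{i,m}$ of $\lambda'=\lfloor\lambda/m\rfloor$ bits each. From $x_0$, take $\kappa m$ bits and view them as an element $\gamma\in G$. We handle each assignment to the remaining bits of $x_0,\ldots,x_k$ separately, and omit these bits from the notation.

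Enumerate $\F_2^\kappa$ as $t_1,\ldots,t_k$. Introduce variables $w=(w_{e,v})$, for $e\in[m]$ and $v\in\F_2^\kappa$, by
$$x_{i,e}=w_{e,\,t_i+\gamma_e}.$$
For each $\gamma$, this only rearranges the blocks. In the new variables,
\begin{equation}\label{eq:blind}
f_i(\gamma,w,z)\text{ does not depend on }w_{e,\,t_i+\gamma_e},\text{ for any }e\in[m].
\end{equation}
Let $F_i(w)$ be the diagonal matrix indexed by $G\times\bits^g$ whose entries are $f_i(\gamma,w,z)$. Let $\mathbf 1$ be the all-ones vector, and let $V_k$ be the $D\times D2^g$ matrix that sums over $z$. Our task is to compute $V_kF_k(w)\cdots F_1(w)\mathbf 1$ for every $w$.

\paragraph{Splitting the identity:}

\begin{claim}\label{clm:split}
For each $i<k$ there is a $G\times G$ matrix $T_i$ with the following properties.
\begin{enumerate}
\item If $T_i[\gamma',\gamma]\ne0$, then $t_{i+1}+\gamma'_e=t_i+\gamma_e$ for all but at most $2\Delta$ indices $e$.
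\item The matrix $I-T_i$ factors through dimension at most $D/2^g$.
\end{enumerate}
The matrix and the factorization can be computed in time $\poly(D)$.
\end{claim}

\begin{proof}
We first work over the rationals. Let $S_e$ be the permutation matrix that adds $t_i+t_{i+1}$ to $\gamma_e$. Put $S=\prod_eS_e$ and $K=\sum_e(I-S_e)/2$. The characters of $G$ diagonalize all these matrices, and $S=(-1)^K$. For a uniformly random character, the eigenvalue of $K$ has the binomial distribution with parameters $m$ and $1/2$. By Hoeffding's inequality, it differs from $m/2$ by more than $\Delta$ with probability at most $2e^{-2\Delta^2/m}=2e^{-g}\le2^{-g}$.

Let $\pi$ be the polynomial of degree at most $2\Delta$ with $\pi(n)=(-1)^n$ for all integers $n$ such that $|n-m/2|\le\Delta$. Put $T_i=S\,\pi(K)$. Each monomial of $\pi(K)$ involves at most $2\Delta$ of the matrices $S_e$, which gives the first property. At most $D/2^g$ eigenvalues of $I-T_i$ are nonzero, which gives the second.

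By Newton's interpolation formula, $\pi$ takes integer values on all integers. So the only denominator in $T_i$ and in the factorization is $D$, which comes from the inverse Fourier transform. Since $D$ is a power of two, we may reduce both modulo $2^g+1$.
\end{proof}

Extend $T_i$ to $G\times\bits^g$ by letting it act as the identity on $z$. Then $I=T_i+U_iV_i$, where $U_i$ has $D$ columns and $V_i$ has $D$ rows. For $i\in[k]$, define the $D$-dimensional vector
$$y_i(w)=V_iF_i(w)\cdots F_1(w)\mathbf 1.$$
Also choose a constant $D$-dimensional vector $y_0$ and a matrix $U_0$ with $U_0y_0=\mathbf 1$. The desired output is $y_k$. Insert $I=T_\nu+U_\nu V_\nu$ between $F_{\nu+1}$ and $F_\nu$, for $\nu=i-1,i-2,\ldots$, and stop expanding a term as soon as it contains a factor $U_\nu V_\nu$. This gives
\begin{equation}\label{eq:rec}
y_i(w)=\sum_{n=0}^{i-1}A_{i,n}(w)\,y_n(w),\qquad\text{where}\quad A_{i,n}=V_i\,F_i\,T_{i-1}\,F_{i-1}\cdots T_{n+1}\,F_{n+1}\,U_n.
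\end{equation}
Each $A_{i,n}(w)$ is a $D\times D$ matrix. We next show that it is a short sum of matrices that are blind to many bits of $w$.

\paragraph{Grouping the paths:}
Fix $n<i$. A \emph{path} is a sequence $\gamma^{(n+1)},\ldots,\gamma^{(i)}$ in $G$ with $T_\nu[\gamma^{(\nu+1)},\gamma^{(\nu)}]\ne0$ for all $n<\nu<i$. Expanding the matrix product writes $A_{i,n}(w)$ as a sum over paths. The contribution of a path depends on $w$ only through the values $f_\nu(\gamma^{(\nu)},w,z)$.

Call $e\in[m]$ \emph{good} for a path if $t_\nu+\gamma^{(\nu)}_e$ has the same value $v_e$ for all $n<\nu\le i$. By Claim \ref{clm:split}, at least $m-2\Delta k=m/2$ indices are good. By \eqref{eq:blind}, the contribution of the path is blind to $w_{e,v_e}$ for every good $e$.

Let $j=\lfloor g/(32\kappa)\rfloor$. By averaging, some cyclic interval of length $2j$ in $[m]$ contains a set $J$ of $j$ good indices. Take the first such $J$ in a fixed order, and call $\tau=(J,(v_e)_{e\in J})$ the \emph{type} of the path. The number of types is at most
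$$m\cdot4^j\cdot k^j\le m2^{g/16}.$$
Let $A_{i,n,\tau}(w)$ be the sum of the contributions of the paths of type $\tau$. It is blind to the $j\lambda'$ bits in $(w_{e,v_e})_{e\in J}$, and $A_{i,n}=\sum_\tau A_{i,n,\tau}$.

\paragraph{The algorithm:}
Compute the arrays $y_1,\ldots,y_k$ in this order, using \eqref{eq:rec}. For each $i,n,\tau$, and each assignment to the blocks of $w$ other than $(w_{e,v_e})_{e\in J}$, do the following.
\begin{enumerate}
\item Compute the matrix $A_{i,n,\tau}(w)$ by enumerating all paths.
\item Apply it to the $W=2^{j\lambda'}$ vectors $y_n(w)$ that extend the assignment, and add the results to $y_i(w)$. For this, use Lemma \ref{lem:batch} with $Q$ the least power of two that is at least $640\kappa k^2$.
\end{enumerate}

\paragraph{Running time:}
We first check the conditions of Lemma \ref{lem:batch}. We have $\log D=8\kappa k^2g\ge8\kappa k^5$, while $Q^2\log Q=O(\kappa^3k^4)$. Also
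$$\log W\ge\frac g{64\kappa}\cdot\frac\lambda{16k^2g}\ge\frac C{1024}\,\kappa^3k^6g,\qquad\text{while}\qquad4Q^2\log D=O(\kappa^3k^6g).$$
So both conditions hold if $C$ is large enough.

Since $D^{5/Q}\le2^{g/16}$, the second step takes time $WD2^{g/16}\poly(\lambda)$. In the first step there are at most $D^k$ paths, and each takes time $D^22^g\poly(\lambda)$. The total is at most $D^{k+3}\poly(\lambda)\le W\poly(\lambda)$. Summing over at most $k^2$ pairs $(i,n)$ and $m2^{g/16}$ types, we spend $D2^{g/8}\poly(\lambda)$ steps per value of $w$. Each value of $w$ accounts for $D$ sums. This proves Lemma \ref{lem:sum}.

\section{The algorithm for IP}\label{sec:alg}

We return to the parameters of Sections \ref{sec:prelim} and \ref{sec:blind}.

\begin{thm}[Products of modular matrices]\label{thm:product}
Given $r\le L$ modular matrices $M_1,\ldots,M_r$, with possibly different moduli, the row sums of $M_1\star\cdots\star M_r$ can be computed deterministically in time $N^22^{-g/2}$.
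\end{thm}

\begin{proof}
Let $P_t$ be the modulus of $M_t$, and let $Z_t=X_tY_t^\top$ over the integers, so that $M_t\equiv Z_t\pmod{P_t}$. Let $k$ be the power of two with $2L\le k<4L$. Then $k$, $g$, and $\lambda$ satisfy the conditions of Lemma \ref{lem:sum}.

\emph{Variables.} We use $r$ disjoint workspaces, $k+1$ spare row variables of $\lambda$ bits each, and a column variable $z\in\bits^g$. Together these have at most $(\log N)/100$ bits. One more row variable and one more column variable hold the rest of the indices. To make the sizes fit, add zero rows to $X_t$ and $Y_t$, keeping at most $2N$ rows in each. This extends $M_t$ by zeros.

A \emph{group} is a set of $2^g$ positions that differ only in $z$. There are at most $4N^22^{-g}$ groups. Each lies within one row, so it suffices to sum $M_1\star\cdots\star M_r$ over every group.

\emph{Boolean blind products.} Apply Lemma \ref{lem:decomp} to $Z_t$ modulo $P$, using the $t$-th workspace. In each resulting product $f\cdot f'$, regard the values of $f$ and $f'$ as integers in $\{0,\ldots,P-1\}$ and expand them in binary. Every bit of a function is blind to whatever the function is blind to. So we obtain a list $\mathcal E_t$ of blind products with Boolean factors, and known integers $c_e$, such that
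\begin{equation}\label{eq:bits}
Z_t\equiv\sum_{e\in\mathcal E_t}c_e\,e\pmod P.
\end{equation}
By \eqref{eq:params}, $|\mathcal E_t|\le(H+1)q^{2j}(1+\log P)^2\le2^{g/(8L)}$.

For $0\le t\le r$, for $e_1\in\mathcal E_1,\ldots,e_t\in\mathcal E_t$, and for each group, define
$$\Sigma(e_1,\ldots,e_t)=\sum_ze_1\cdots e_t\cdot M_{t+1}\cdots M_r\ \in\{0,\ldots,2^g\}.$$
We compute these numbers for $t=r,r-1,\ldots,0$. The case $t=0$ gives the desired group sums.

\emph{The case $t=r$.} Fix $e_1,\ldots,e_r$, with permutations $\theta_1,\ldots,\theta_r$, and let $\theta$ be their composition. The $\theta_t$'s read and change disjoint sets of variables, and none involves $z$. So they commute, and $\theta$ permutes the groups. For the same reason, after composing with $\theta$, the $2r$ Boolean factors of $e_1\cdots e_r$ are blind to $2r$ distinct $\lambda$-bit variables.

Add $k-2r$ factors equal to $1$, assign a spare variable to each of them, and take another spare variable as $x_0$. Apply Lemma \ref{lem:sum} for each assignment to the remaining variables. This computes $\Sigma(e_1,\ldots,e_r)$ for all groups, in amortized time $2^{g/8}\polylog(N)$ per group.

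\emph{From $t$ to $t-1$.} Fix a group and $e_1,\ldots,e_{t-1}$, and consider the integer
$$\Sigma^*=\sum_ze_1\cdots e_{t-1}\cdot Z_t\cdot M_{t+1}\cdots M_r.$$
By \eqref{eq:bits}, $\Sigma^*\equiv\sum_{e\in\mathcal E_t}c_e\,\Sigma(e_1,\ldots,e_{t-1},e)\pmod P$. Since $0\le\Sigma^*\le2^gRN^2<P$, this determines $\Sigma^*$. Next, $\Sigma^*\equiv\Sigma(e_1,\ldots,e_{t-1})\pmod{P_t}$. Since $P_t>2^g$, this determines $\Sigma(e_1,\ldots,e_{t-1})$.

\emph{Running time.} The preprocessing takes time $rN^22^{-g}$. For each $t$ there are at most $2^{g/8}$ tuples $(e_1,\ldots,e_t)$. So the rest of the algorithm takes time
$$4N^22^{-g}\cdot2^{g/8}\cdot2^{g/8}\cdot\polylog(N),$$
and the total is at most $N^22^{-g/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $L=\max\{L_0,\lceil\log c\rceil\}$. This is at most $(\log N)^{1/20}$ once $N$ exceeds an absolute constant. By Lemma \ref{lem:primes} and Theorem \ref{thm:product}, the running time is at most
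$$2^{g/8}\big(N^{1.1}+N^22^{-g/2}\big)\le N^22^{-g/4}\le N^{2-1/(8L^{13})}.$$
Since $L=O(\log c)$, the theorem follows.
\end{proof}

\section{Applications}\label{sec:apps}

\paragraph{Maximum inner product and exact closest pair.}

\begin{cor}\label{cor:exact}
Under the conditions of Theorem \ref{thm:main}, and within the same deterministic time bound, one can compute for every $a\in A$ its maximum and minimum inner product with $B$, and the number of $b\in B$ at each Hamming distance from $a$. In particular, this solves Hamming closest pair and furthest pair exactly.
\end{cor}

\begin{proof}
The extreme inner products can be read off the counts. The Hamming distance between $a$ and $b$ is the inner product of $(a,\mathbf 1-a)$ and $(\mathbf 1-b,b)$. Doubling the dimension increases $L$ by at most one in the proof of Theorem \ref{thm:main}.
\end{proof}

\paragraph{Approximate closest pair.}
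We reduce the dimension to $O(\delta^{-2}\log N)$ by hashing, as is done in \cite{ACW16,CW19}.

\begin{proof}[Proof of Theorem \ref{thm:apx}]
The Hamming metric is a special case of $\ell_1$, so consider $\ell_p$ for $p\in\{1,2\}$. Sorting detects distance zero. Otherwise, the minimum distance $\rho^*$ lies between $1$ and $\poly(N)$. Let $\eta=\delta/3$.

Fix a radius $\rho$. We use the hash functions of \cite{DIIM04}. Let $v$ be a vector of independent standard $p$-stable variables (Cauchy for $p=1$, Gaussian for $p=2$), and let $t$ be uniform in $[0,1)$. It suffices to sample these to $O(\log N)$ bits. Put each point $a$ in bucket $\lfloor\ip va/\rho+t\rfloor$, and label the buckets with independent random bits. Two points at distance $y\rho$ receive different labels with probability
$$F(y)=\tfrac12\,\E\big[\min\{1,\,y|v_1|\}\big].$$
The function $F$ is increasing. Restricting to the event $|v_1|\le1/2$ shows that $F(1+\eta)-F(1)=\Omega(\eta)$.

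Replace each point by $O(\eta^{-2}\log N)$ independent labels. By Hoeffding's inequality, with probability $1-N^{-3}$, a fixed threshold on the Hamming distance accepts all pairs at distance at most $\rho$, and rejects all pairs at distance at least $(1+\eta)\rho$. Corollary \ref{cor:exact}, with $c=O(\eta^{-2})$, decides whether some pair is accepted.

Try $\rho=1,(1+\eta),(1+\eta)^2,\ldots$ until some pair is accepted. At that point $\rho/(1+\eta)\le\rho^*\le(1+\eta)\rho$. Since $(1+\eta)^2\le1+\delta$, we may output $(1+\eta)\rho$. The hashing takes time $dN^{1+o(1)}$ in total. There are $O(\eta^{-1}\log N)$ radii. In the stated range of $\delta$, this factor is absorbed by the saving $N^{\Omega(1/\log^{13}(1/\delta))}\ge2^{\Omega((\log N)^{9/22})}$.
\end{proof}

Corollary \ref{cor:exact} treats each $a\in A$ separately. So the same proof approximates the distance from every $a\in A$ to its nearest neighbor and to its furthest neighbor in $B$.

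\paragraph{The dependence of $\delta$ on $\epsilon$.}
Let $\epsilon_{\OV}(c)$ be the supremum of all $\epsilon$ such that $\OV_{N,c\log N}$ has a randomized $O(N^{2-\epsilon})$-time algorithm. Let $\epsilon_{\CP}(\delta)$ be the supremum of all $\epsilon$ such that Euclidean $\delta$-$\Apx$-$\CP_{N,d}$ has a randomized $N^{2-\epsilon}\poly(d)$-time algorithm. We use the following reduction, which applies equally to randomized algorithms.

\begin{lem}[\cite{AR23}, Corollary 5.4]\label{lem:AR}
If $\IP_{N,c\log N}$ has no $N^{2-\epsilon}$-time algorithm, then Euclidean $\delta$-$\Apx$-$\CP_{N,d'}$ has no $N^{2-2\epsilon}$-time algorithm, for some $\delta=\tilde\Theta((\epsilon/c)^2)$ and $d'=O_{c,\epsilon}(\log N)$.
\end{lem}

\begin{cor}\label{cor:tight}
As $\delta\to0$, we have $\epsilon_{\CP}(\delta)=\Omega(1/\log^{13}(1/\delta))$. If $\epsilon_{\OV}(c)=O(1/\log c)$, then also $\epsilon_{\CP}(\delta)=O(1/\log(1/\delta))$.
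\end{cor}

\begin{proof}
The first bound is Theorem \ref{thm:apx}. For the second, let $c=\lfloor\delta^{-1/3}\rfloor$ and $\epsilon=C/\log c$, for a large constant $C$. By assumption, OV in dimension $c\log N$ has no $N^{2-\epsilon}$-time algorithm, so neither does IP. For small $\delta$, the approximation parameter given by Lemma \ref{lem:AR} exceeds $\delta$. Hence $\epsilon_{\CP}(\delta)\le2\epsilon$.
\end{proof}

\paragraph{Max-SAT.}

\begin{cor}
Let $2\le c\le2^{n^{1/22}}$. Max-SAT on $n$ variables and $cn$ clauses of arbitrary width can be solved deterministically in time $2^{n-\Omega(n/\log^{13}c)}$.
\end{cor}

\begin{proof}
As in \cite{Wil05}, split the variables into two halves. Map each assignment to one half to the indicator vector of the clauses that it fails to satisfy. The inner product of two such vectors, one from each half, is the number of clauses violated by the combined assignment. Apply Corollary \ref{cor:exact} with $N=2^{\lceil n/2\rceil}$ and $d\le2c\log N$.
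\end{proof}

\end{document}
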